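# Stable formation of cavitation in three-dimensional polyconvex elastodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the first singularity of an elastic solid can be the formation of vacuum, rather than of a shock, for an open set of smooth initial data without symmetry. The stored energy is explicit, isotropic and polyconvex, and is an arbitrarily small perturbation of a compressible neo-Hookean law. First, we show that its strong shear waves obey a system which is linearized by an inversion and has explicit self-similar cusps. Second, we determine all non-decaying three-dimensional modes of these cusps. Third, we prove nonlinear stability on the whole space up to the first singular time $T$. The deformation gradient grows like $(T-\tau)^{-1}$, and the density tends to zero at every singular point. Consequently, these data admit no global entropy solution with values in a compact set of states.

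## 1. Introduction

### 1.1 Cavitation from smooth data

**The question.** The motion $y(\tau,X)$ of a homogeneous hyperelastic body obeys

$$y_{\tau\tau}=\operatorname{div}DW(\nabla y),\qquad X\in\mathbb R^3,\tag{1.1}$$

and its particle density is $1/\det\nabla y$. LeFloch [19] recently developed a theory of relativistic and classical elastodynamics in which this density may vanish. As there, we call such vanishing *cavitation*. His strong solutions carry the zero-density set along the flow, so their cavities must be present initially.

We ask whether cavitation can arise from regular data, before any shock, in a way that survives all small perturbations. Gas dynamics suggests a negative answer. Cicortas, Rodnianski, and Sandine [7] proved that the known self-similar implosions of the isentropic Euler equations are unstable to shock formation, and they conjecture the same for all classical implosions. We show that solids behave differently.

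**The constitutive law.** We consider

$$W(F)=\frac12|F|^2+\varepsilon E(F)+h(\det F),\qquad E(F)=\frac{|\operatorname{cof}F|^2}{|F|^2}-\frac43\,\frac{(\det F)^2}{|\operatorname{cof}F|^2}.\tag{1.2}$$

Here $h$ is any smooth convex function on $(0,\infty)$ which is affine on some half-line $[J_0,\infty)$. The law is frame-indifferent and isotropic. For small $\varepsilon$, the function $W-\frac14|F|^2$ is polyconvex in the sense of Ball [2]. One may choose $h$ so that $W\to\infty$ as $\det F\to0$ or $|F|\to\infty$, and so that the identity is stress-free.

### 1.2 Main results

We call initial data $(y_0,y_1)$ *regular* if $y_0$ is a diffeomorphism of $\mathbb R^3$ and $y_0-X,\ y_1\in C_c^\infty$.

**Theorem 1.1 (Stable formation of cavitation).** *There exist $\varepsilon_0>0$ and an integer $k_*$ with the following property. For every law (1.2) with $0<\varepsilon<\varepsilon_0$, there is a nonempty set of regular data, open for the $H^{k_*+1}\times H^{k_*}$ topology, whose classical solutions have a finite maximal time $T$ and satisfy the following.*

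*(i) Blow-up of the strain. One has $\inf\det\nabla y>0$ on $[0,T)\times\mathbb R^3$, and*
$$\|\nabla y(\tau)\|_{L^\infty}\asymp(T-\tau)^{-1}.$$

*(ii) Every singular point is a vacuum point. There is a nonempty compact set $\mathcal C\subset\mathbb R^3$ such that $y$ extends smoothly to $\{T\}\times(\mathbb R^3\setminus\mathcal C)$, while*
$$\det\nabla y(\tau,X)\to+\infty\quad\text{as }(\tau,X)\to(T,X_*),\qquad X_*\in\mathcal C.$$

*(iii) Asymptotic profile. For each $X_*\in\mathcal C$ there are a unit vector $\mathbf n$, numbers $C_*>0$ and $\kappa\in(0,\frac15)$, and one of the explicit cusps $U_m$ of Section 2.3 such that, as $\lambda\downarrow0$,*
$$\det\nabla y(T-\lambda,X_*-\lambda\mathbf n)\sim C_*\lambda^{-\kappa},$$
$$\lambda\nabla y(T-\lambda,X_*-\lambda\mathbf n+\lambda^3x\mathbf n)\to\sqrt\varepsilon\,\partial_xU_m(-1,x)\otimes\mathbf n\qquad(|x|\le1).$$

An *entropy solution* is a weak solution which satisfies the local energy inequality, with its initial term. The next statement bears on the global existence problem posed by Ball [4].

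**Corollary 1.2 (Nonexistence of bounded entropy solutions).** *The data of Theorem 1.1 admit no entropy solution on $[0,T)\times\mathbb R^3$ for which $(y_\tau,\nabla y)$ stays in a compact subset of $\mathbb R^3\times\{\det F>0\}$.*

**Scope.** The data are large. The particle velocity becomes unbounded, and the result concerns the non-relativistic equations only. We do not continue the solution beyond $T$, so we do not claim that a hole of positive volume opens. On $\{\det F\le J_0\}$ the law enters only through local well-posedness, and any symmetric hyperbolic modification there is allowed.

**The mechanism.** At large shear all wave speeds tend to one. Relative to that speed, the shear vector $b\in\mathbb R^2$ solves a system of two conservation laws. After a change of coordinates, the two components of $b/|b|^2$ are freely transported in opposite directions. Infinite strain occurs when their zeros cross, which is a stable event. The longitudinal stretch is carried by a third family of characteristics. These converge at the cusp, and the volume diverges.

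### 1.3 Related results in the literature

**Elastic solids.** Shock formation for elastic waves goes back to John [16]; see also [1]. Ball [3] constructed equilibria with cavities. Pericak-Spector and Spector [23] constructed radial motions in which a cavity opens, and these were reexamined in [12]. Those motions are weak solutions which coexist with a smooth solution having the same data. In Theorem 1.1 it is the unique smooth solution that cavitates.

**Fluids and other systems.** Smooth implosions were constructed in [22]. The implosions of Chen, Shkoller, and Vicol [6] require the pressure to vanish at the center, and without symmetry they are stable with finite codimension. Jenssen and Johnson [15] found radial self-similar flows with a one-point vacuum at collapse. Amplitude blow-up is also known for one-dimensional systems [14, 18], and Speck [25] proved stable blow-up of ODE type for certain scalar wave equations. To our knowledge, Theorem 1.1 is the first result in which the strain of a three-dimensional polyconvex solid becomes infinite at the first singular time for an open set of data.

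**Methods.** Our explicit solutions use the energy as a coordinate, as in [5]. The link between such changes of variables and conformal maps is due to Ferapontov [11], and the crossing mechanism resembles the cusps of relativistic strings [26]. The top-order estimate is a red-shift estimate in the sense of [9, 22]. Spectral analysis in a backward cone is a standard approach to self-similar blow-up; see [10]. Section 5 exploits a thin slab along a characteristic hypersurface, as in [20], and Section 6 uses the singular-limit estimates of [17].

### 1.4 Outline of this paper

**Part I.** Section 2 constructs the cusps, and Section 3 proves their linear stability.

**Part II.** Section 4 follows the nonlinear solution through smaller and smaller scales. Section 5 excludes earlier singularities outside the causal past of the cusps. Section 6 constructs the data and completes the proofs.

The constants introduced below are fixed in the order $(g,\gamma)$, $\theta$, $\sigma$, $(K,R,k)$, $n_0$, $\varepsilon$, $M$, $\ell_0$.

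# Part I. The cusp and its linear stability

## 2. An explicit family of cusps

### 2.1 Polyconvexity and hyperbolicity

**Lemma 2.1.** *For small $\varepsilon$, the function $\frac14|F|^2+\varepsilon E(F)$ extends to a convex function on all matrices, and (1.1) is symmetric hyperbolic in $(y_\tau,\nabla y)$.*

*Proof.* Both quotients in $E$ are homogeneous of degree two, and the first is smooth for $F\ne0$. To bound the Hessian of the second, it suffices to take $F=\operatorname{diag}(s_1,1,s_3)$ with $s_1\ge1\ge|s_3|$. The polynomials $\det(F+\cdot)/s_1$ and $\operatorname{cof}(F+\cdot)/s_1$ have bounded coefficients, and $|\operatorname{cof}F|/s_1\ge1$. Thus $D^2E$ is bounded on matrices of rank at least two.

The function $E$ extends continuously to the other matrices, which have codimension four. Convexity follows by using generic segments. By the Piola identity, (1.1) is a second-order system whose coefficient tensor is
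$$I+\varepsilon D^2E+h''\operatorname{cof}F\otimes\operatorname{cof}F\ge\tfrac12I.\qquad\square$$

We use the standard theory of symmetric hyperbolic systems [21, Chapter 2]. It gives uniqueness, $H^k$ energy estimates, and existence near a smooth approximate solution on a compact domain of dependence. It also gives the continuation criterion, which localizes to cones: a solution stays smooth while $\nabla y$ remains in a compact subset of $\{\det F>0\}$ and $\partial\nabla y\in L^1_\tau L^\infty_X$. Throughout, $\nabla$ denotes spatial derivatives and $\partial$ denotes all derivatives.

### 2.2 Moving frames

Fix $g>2$ close to $2$, and let $B_0$ be the $3\times2$ matrix with columns $\sqrt{g-1}\,e_2$ and $\sqrt{g+1}\,e_3$. A *frame* consists of a scale $\lambda$, an apex $(\tau_0,X_0)$, a rotation $Q$, and two vectors $y_*,v_*$. It defines coordinates $(t,x,x')$, with $x'=(x_2,x_3)$, and an unknown $u$ by

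$$\tau=\tau_0+\lambda t,\qquad X=X_0+Q(\lambda t+\lambda^3x,\ \lambda^2x'),\qquad y=y_*+\lambda tv_*+\lambda^2(B_0x'+\sqrt\varepsilon\,u).$$

With $\ell=\lambda/\sqrt\varepsilon$, we have

$$(\nabla y)Q=(u_x/\ell,\ B_0+\sqrt\varepsilon\,\nabla'u).\tag{2.1}$$

Where $\det\nabla y\ge J_0$, equation (1.1) becomes

$$\mathcal N(u):=2u_{tx}+\Delta'u+A^{ij}(\nabla u)\partial_i\partial_ju-\lambda^2u_{tt}=0.\tag{2.2}$$

Here $A$ is the Hessian, with respect to $\nabla u$, of $E$ evaluated at (2.1). For $u_x\ne0$, this function is smooth in $(\nabla u,\ell^2,\sqrt\varepsilon)$ up to $\ell=\varepsilon=0$.

For $B$ near $B_0$, write the nonzero eigenvalues of $BB^T$ as $g_B-d_B$ and $g_B+d_B$. We again denote their unit eigenvectors by $e_2,e_3$, and put $e_1=e_2\times e_3$. In this basis,

$$\Phi_B(f):=\lim_{\ell\to0}E(f/\ell,B)=\frac{\mathsf q}{|f|^2}-\frac43\frac{(g_B^2-d_B^2)f_1^2}{\mathsf q},\tag{2.3}$$

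where $\mathsf q=2g_Bf_1^2+(g_B+d_B)f_2^2+(g_B-d_B)f_3^2$.

We set $D_\theta(t,x,x')=(\theta t,\theta^3x,\theta^2x')$ and $S_\theta u=\theta^{-2}u\circ D_\theta$. Replacing $\lambda$ by $\theta\lambda$ replaces $u$ by $S_\theta u$. A function has *degree* $\mu$ if $w\circ D_\theta=\theta^\mu w$.

### 2.3 The profiles

**Lemma 2.2 (Exact shear waves).** *Given smooth functions $\phi_1(p)$ and $\phi_2(q)$, set*
$$t=\frac{q-p}2,\qquad x=\int_0^p\phi_1^2+\int_0^q\phi_2^2,\qquad Y=\sqrt{d_B}\Big(e_2\int_0^p\phi_1+e_3\int_0^q\phi_2\Big).$$
*Wherever $N:=\phi_1^2+\phi_2^2>0$, one has $2Y_t+\nabla\Phi_B(Y_x)=0$.*

*Proof.* We have $\partial_x=(\partial_p+\partial_q)/N$ and $\partial_t=2(\phi_1^2\partial_q-\phi_2^2\partial_p)/N$. Hence, in the basis $(e_2,e_3)$,
$$Y_x=\sqrt{d_B}\,\frac{(\phi_1,\phi_2)}N,\qquad Y_t=2\sqrt{d_B}\,\phi_1\phi_2\frac{(-\phi_2,\phi_1)}N.$$
At $f_1=0$, formula (2.3) gives $\nabla\Phi_B=4d_Bf_2f_3(f_3,-f_2)/|f|^4$. Substitution proves the claim. ∎

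Take $\phi_1=a_1p$, $\phi_2=a_2q$ and $B=B_0+\sqrt\varepsilon\,G$. The *cusps* are

$$U_m=Y+Gx'+t^2v,\qquad m=(a_1,a_2,G,v)\in\mathbb R^{11}.$$

They have degree two, are smooth off $\{t=x=0\}$, and solve (2.2) with $\ell=0$. We work near $m_0=(1,1,0,0)$, where

$$t=\frac{q-p}2,\qquad x=\frac{p^3+q^3}3,\qquad U=\frac{p^2e_2+q^2e_3}2,\qquad b:=U_x=\frac{pe_2+qe_3}{p^2+q^2}.$$

The matrix $\mathsf H=\frac12D^2\Phi_{B_0}(b)$ has the orthonormal eigenvectors $Nb_p$, $Nb_q$, $e_1$, with eigenvalues

$$c_+=2q^2,\qquad c_-=-2p^2,\qquad c_0=-N\frac{z^2+\iota}{g+z},\tag{2.4}$$

where $z=(p^2-q^2)/N$ and $\iota=(g^2-4)/3$. The first two follow by differentiating $\nabla\Phi_{B_0}(b)=4pq(q,-p)/N$. The third is the coefficient of $f_1^2$ in (2.3). For general $m$ we put $c_0=\frac12\partial_{f_1}^2\Phi_B(Y_x)$.

**Lemma 2.3 (Compression rates and the longitudinal mode).** *If $g>2$ is close to $2$, the following hold.*

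*(i) For $t<0$ and $i\in\{+,-,0\}$, one has $t\,\partial_xc_i\le\frac52$.*

*(ii) For $m$ near $m_0$, there is a function $Z_m(t,x)$ of degree $r(m)\in(\frac{14}5,3)$ such that*
$$\partial_tZ_m+c_0\partial_xZ_m=0,\qquad\partial_xZ_m>0.$$
*For some $K_0$, it is smooth on $\{t<0\}\cup\{|x|>K_0|t|^3\}$, and it depends smoothly on the parameters.*

*Proof.* We have $t\partial_xc_+=2q(q-p)/N\le1+\sqrt2$, and likewise for $c_-$. At $t=-1$, write $p=\xi+1$ and $q=\xi-1$, so that $x=2\xi+\frac23\xi^3$. For $g=2$,
$$c_0=-\frac{4\xi^2}{1+\xi+\xi^2},\qquad-\partial_xc_0=\frac{2(2\xi+\xi^2)}{(1+\xi^2)(1+\xi+\xi^2)^2}\le2.$$
The function $t\partial_xc_0$ has degree zero and is continuous on the unit circle, jointly with the parameters. The bound $\frac52$ therefore holds for $(g,m)$ near $(2,m_0)$.

It follows that $\mathsf m(x)=3x+c_0(-1,x)$ satisfies $\mathsf m'\ge\frac12$ and has a unique zero $x_0$. Put $r=\mathsf m'(x_0)$ and
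$$Z(-1,x)=(x-x_0)\exp\int_{x_0}^x\Big(\frac r{\mathsf m(s)}-\frac1{s-x_0}\Big)ds.$$
Extend $Z$ with degree $r$. The transport equation is then equivalent to $(3x-tc_0)Z_x=rZ$, which holds and gives $Z_x>0$. Near $t=0$ it is a regular differential equation along $x=\pm1$, so $Z$ extends as stated.

Finally, at $m_0$ and $t=-1$, formula (2.4) gives
$$c_0=-\iota+O(\xi^2+\iota^2),\qquad\partial_xc_0=\tfrac12(\iota-8\xi)+O(\xi^2+\iota^2).$$
Hence $x_0$ corresponds to $\xi=\iota/6+O(\iota^2)$, and $r=3-\iota/6+O(\iota^2)$. ∎

We fix such a $g$, and a number $\gamma$ with $r(m_0)-2<\gamma<1$. Our *reference solutions* are $V_{m,\alpha}=U_m+\alpha Z_me_1$. Since $\Phi_B$ is even in $f_1$, the function $Z_me_1$ solves the equation linearized at $U_m$. Thus, on compact subsets of the domain of $Z_m$ and with all derivatives,

$$\mathcal N(V_{m,\alpha})=O(\alpha^2+\ell^2).\tag{2.5}$$

We also have the exact identities

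$$S_\theta V_{m,\alpha}=V_{m,\theta^{r(m)-2}\alpha},\qquad\det(\partial_xV_{m,\alpha},B)=\alpha\sqrt{g_B^2-d_B^2}\;\partial_xZ_m.\tag{2.6}$$

### 2.4 An energy current

Consider $\mathcal P=2\partial_t\partial_x+\Delta'+A^{ij}\partial_i\partial_j-\lambda^2\partial_t^2$, with $A^{ji}=(A^{ij})^T$. For large $\Gamma$, put $\mathsf T=\partial_t-\Gamma\partial_x$ and
$$\mathsf V(\nabla\psi)=\partial_i\psi\cdot A^{ij}\partial_j\psi+(2\Gamma-\lambda^2\Gamma^2)|\psi_x|^2+|\nabla'\psi|^2.$$
We define a current $J[\psi]$ by its value on a covector $\nu=(\nu_t,\bar\nu)$, with $\bar\nu=(\nu_x,\nu')$:

$$\nu(J)=\tfrac12\nu(\mathsf T)\big(\lambda^2|\mathsf T\psi|^2+\mathsf V(\nabla\psi)\big)-(1-\lambda^2\Gamma)\nu_x|\mathsf T\psi|^2-\mathsf V(\mathsf T\psi\otimes\bar\nu,\nabla\psi).\tag{2.7}$$

Writing $\partial_t=\mathsf T+\Gamma\partial_x$ in $\mathcal P$, we find

$$\operatorname{div}J=-\mathsf T\psi\cdot\mathcal P\psi+O(|\partial A|\,|\nabla\psi|\,|\partial\psi|).\tag{2.8}$$

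At $\ell=\varepsilon=0$, the linearization of (2.2) at $U$ is
$$\mathcal Lw=2w_{tx}+\Delta'w+2\partial_x(\mathsf Hw_x).$$
For this operator, we call $\nu$ *timelike* if

$$\nu_x<0,\qquad-2\nu_t\nu_x>|\nu'|^2+2c_i\nu_x^2\quad\text{for all }i.\tag{2.9}$$

The Cauchy–Schwarz inequality for $\mathsf V$ shows that $\nu(J)$ is then positive definite in $\partial\psi$.

A *lens* is a compact region whose base has a timelike inward conormal and whose other faces have timelike outward conormals. Positivity persists under small changes of $A$ and $\lambda$, and (2.7) symmetrizes the system for $(\mathsf T\psi,\nabla\psi)$. The standard theory therefore applies to (2.2) on the lenses used below, uniformly for small $\ell$ and $\varepsilon$.

## 3. Linear stability without symmetry

### 3.1 A self-similar foliation

For $K>K_0$ large, let $\Omega=\{x\ge Kt^3\}\setminus\{0\}$ and $\zeta=1/(10K)$. Let $t_-\in(-\frac65,-1)$ and $t_+<4$ be the two largest roots of $t^3=10(1+t)$. The segment
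$$\zeta x=1+t,\qquad t_-\le t\le t_+,$$
meets each dilation orbit in $\Omega$ once, transversally. Let $\varrho$ be the function of degree one on $\Omega$ which equals one on this segment. There,
$$\nu:=-d\varrho=\omega(1,-\zeta,0),\qquad\omega=(3+2t)^{-1}\ge\tfrac1{11}.$$

By homogeneity, $|c_i|\le C(|t|+|x|^{1/3})^2$ and $|\partial_xc_i|\le C(|t|+|x|^{1/3})^{-1}$. Hence $\zeta c_i=O(K^{-1/3})$ on the segment. Both $\nu$ and the outward conormal $(3Kt^2,-1,0)$ of $\Omega$ are therefore timelike. For $K$ large we also have

$$-\partial_xc_i\le\tfrac{11}4\,\omega(1-\zeta c_i)\qquad\text{on }\{\varrho=1\}.\tag{3.1}$$

Indeed, where $|x|\le K^{1/2}$ we have $t=-1+O(K^{-1/2})$, and Lemma 2.3(i) applies. Elsewhere $\partial_xc_i=O(K^{-1/6})$.

Fix $R\ge8$ so large that all the regions

$$\{(t,x)\in\Omega,\ \varrho_1\le\varrho\le1,\ |x'|\le R_0+R_1\varrho^2\},\qquad\varrho_1>0,\quad R_0\ge0,\quad R_1\ge R/2,\tag{3.2}$$

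are lenses. This is possible by (2.9), since the lateral conormal is $d|x'|-2R_1\varrho\,d\varrho$. We put
$$\Sigma_R=\{\varrho=1,\ |x'|\le R\},\qquad\|w\|_{k,R}^2=\sum_{|\beta|\le k}\int_{\Sigma_R}|\partial^\beta w|^2,$$
and abbreviate $\|w\|_k=\|w\|_{k,R}$. The sum includes transversal derivatives. For solutions of $\mathcal Lw=0$, this norm is equivalent to the $H^k\times H^{k-1}$ norm of the Cauchy data.

### 3.2 Damping of high derivatives

**Lemma 3.1 (Red-shift estimate).** *Let $k$ be large and $0<\vartheta<1$. On $\{\vartheta\le\varrho\le1,\ |x'|\le R\varrho^2\}$, let*
$$\mathcal P=\mathcal L+P^{ij}\partial_i\partial_j-\lambda^2\partial_t^2,\qquad P^{ji}=(P^{ij})^T.$$
*Suppose that $\lambda$ and $\sup_\varrho\|P\circ D_\varrho\|_{k-1}$ are small, depending on $k$ and $\vartheta$. Then*
$$\|S_\vartheta w\|_k\le C_k\vartheta^2\|w\|_k+C_k\sup_{\vartheta\le\varrho\le1}\Big(\frac\vartheta\varrho\Big)^2\|S_\varrho w\|_{k-1}+C_{k,\vartheta}\sup_{\vartheta\le\varrho\le1}\|S_\varrho\mathcal Pw\|_{k-1}.$$

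*Proof.* **1.** *The differentiated equations.* First take $\mathcal P=\mathcal L$. Let $w_i$ be the components of $w$ in the eigenbasis of $\mathsf H$, which has degree zero. Put $\psi=\psi_{j_0,j_1}=\partial_t^{j_0}\partial_x^{j_1}\partial'^{\,j'}w_i$, with $j_0+j_1+|j'|=k-1$, and write $c=c_i$. Apart from the source,
$$2\psi_{tx}+\Delta'\psi+2c\psi_{xx}=-2j_1c_x\psi_x-2j_0c_t\,\partial_x\psi_{j_0-1,j_1+1}+\mathcal R+O_k(|\partial^{\le k-1}w|).$$
The term $\mathcal R$ contains first derivatives of the three components with the same multi-index. Its coefficients do not depend on $k$.

**2.** *The principal commutator.* We use (2.7) with $\Gamma\varrho^2$ in place of $\Gamma$, so that the current is homogeneous. This adds $O(|\partial\psi|^2)$ to its divergence. With $L\psi=\psi_t+c\psi_x$, we have on $\{\varrho=1\}$
$$\nu(J)=\omega\Big(\zeta|L\psi|^2+(1-\zeta c)(\Gamma+c)|\psi_x|^2+\tfrac12(1+\Gamma\zeta)|\nabla'\psi|^2\Big).$$
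The first commutator contributes
$$2j_1c_x\psi_x\mathsf T\psi=-2j_1c_x(\Gamma+c)\psi_x^2+2j_1c_x\psi_xL\psi$$
to $\operatorname{div}J$. By (3.1), this is at most $(\frac{11}2+\frac14)j_1\,\nu(J)$ for $\Gamma$ large, independently of $k$.

**3.** *Summation.* Let $\mathbb E(\varrho)$ be the sum of the fluxes through $\Sigma_R$ of these currents for $S_\varrho w$, with weights $k^{-2j_0}$. In $-\varrho\,\mathbb E'$, the dilation contributes $-2(j_0+3j_1+2|j'|)\nu(J)$, up to a multiple of $\nu(J)$ independent of $k$. The weights bound the second commutator by $C\mathbb E$, with $C$ independent of $k$. The lateral fluxes have the favorable sign. Therefore
$$-\varrho\,\mathbb E'\le-\Big(\frac{k-1}4-C\Big)\mathbb E+C_k\|S_\varrho w\|_{k-1}^2+C_{k,\vartheta}\|S_\varrho\mathcal Pw\|_{k-1}^2.$$

For general $\mathcal P$, we include $\lambda$ and the conjugated matrices $P^{ij}$ in (2.7). By the Sobolev product estimates, the additional errors are at most $\mathbb E+\|S_\varrho w\|_{k-1}^2$ under the smallness assumption. We take $k$ large and integrate. ∎

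### 3.3 The complete list of slow modes

**Proposition 3.2 (Linear stability).** *For large $k$, every solution of $\mathcal Lw=0$ in $\{\varrho\le1,\ |x'|\le R\varrho^2\}$ has a component $w^1$ in the $22$-dimensional space $\mathcal E$ with basis*
$$U_x,\quad U_t,\quad x_jU_x,\quad e_i,\quad te_i,\quad x_je_i,\quad t^2e_i,\quad\partial_{a_1}U,\quad\partial_{a_2}U,\quad Ze_1\qquad(i=1,2,3,\ j=2,3),$$
*such that $\|w^1\|_k\le C\|w\|_k$ and, for every $\gamma'<1$,*
$$\|S_\varrho(w-w^1)\|_k\le C_{\gamma'}\varrho^{\gamma'}\|w\|_k,\qquad0<\varrho\le1.$$

*Proof.* **1.** *Reduction to smooth modes.* Lemma 3.1 and the energy estimate at order $k-1$ give
$$\|S_{1/2}^nw\|_k\le C4^{-n}\|w\|_k+C_n\|w\|_{k-1}.$$
Hennion's theorem [13] states that such an inequality, with a compactly embedded weaker norm, bounds the essential spectral radius by $\frac14$. Take $r-2<\gamma'<1$. The spectral subspace $\mathcal E'$ for eigenvalues of modulus at least $2^{-\gamma'}$ is finite-dimensional, and the asserted decay holds on the spectral complement.

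The same statement holds at every higher Sobolev order. The spectral projections agree on the smoother data, which are dense. Thus $\mathcal E'$ does not depend on $k$ and consists of smooth functions. The dilations act on it as a matrix group. Its elements are therefore sums of homogeneous functions, possibly with logarithmic factors, whose degrees have real part less than three.

The listed functions belong to $\mathcal E'$. They are independent, as one sees by comparing degrees and noting that $U_t$, $\partial_{a_1}U$, $\partial_{a_2}U$ solve $w_t+\mathsf Hw_x=0$. Indeed $\partial_{a_1}U=\frac12p^2e_2-\frac23p^3b$ vanishes on $p=0$ but not on $q=0$, and symmetrically for $a_2$.

It remains to prove that $\dim\mathcal E'\le22$. We use the following consequence of Taylor's formula: a smooth function on $\mathbb R$ whose dilates span a finite-dimensional space is a polynomial.

**2.** *Planar modes.* Suppose that $w\in\mathcal E'$ is independent of $x'$, and extend it to $\Omega$ by dilation. Then $w_t+\mathsf Hw_x$ depends only on $t$, so it is a polynomial. After subtracting a combination of $te_i$ and $t^2e_i$, we may assume that $w_t+\mathsf Hw_x=0$.

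The component along $e_1$ solves the same transport equation as $Z$. The level sets of $Z$ in $\Omega$ are connected, since $Z$ has positive degree and vanishes on a single orbit. This component is thus a smooth function of $Z$, hence a polynomial in $Z$. As $2r>3$, it lies in the span of $1$ and $Z$.

For the other two components, the equation reads $b_p\cdot w_q=b_q\cdot w_p=0$. Thus $w_p=\mu_1b_p$ and $w_q=\mu_2b_q$. Put $\mathsf d=(\mu_1-\mu_2)/N$. Since $Nb_{pq}=-2qb_p-2pb_q$, equality of mixed derivatives gives
$$\partial_q\mu_1=2q\,\mathsf d,\qquad\partial_p\mu_2=-2p\,\mathsf d.$$
Consequently $(N\mathsf d)_{pq}=2q\mathsf d_p+2p\mathsf d_q$, that is, $\mathsf d_{pq}=0$.

In the variables $(p,q)$, the interior of $\Omega$ is a half-plane which projects onto each whole axis. Hence $\mathsf d_p$ and $\mathsf d_q$ are smooth functions of one real variable, and $\mathsf d$ is a polynomial. Its degree is that of $w$ minus one, so it is affine. If $\mathsf d=0$, then $\mu_1=\mu_2$ is constant and $w\in\operatorname{span}(b,e_2,e_3)$.

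There are thus at most $6+2+6=14$ planar modes, and these are the listed ones. Their degrees are at least $-1$. Only $U_x$ and the three constants have degree less than one.

**3.** *Transverse dependence.* The derivatives $\partial_2,\partial_3$ map $\mathcal E'$ into itself and lower degrees by two, so they are nilpotent. If a second transverse derivative of $w$ were nonzero, further differentiation would produce a nonzero planar mode of degree less than $-1$. This is impossible. Therefore $\partial_2w$ and $\partial_3w$ are planar modes of degree less than one, and $\dim\mathcal E'\le14+2\cdot4=22$. ∎

From now on we fix such a $k\ge8$.

# Part II. The nonlinear evolution up to the first singular time

## 4. Renormalization

### 4.1 One step

**Proposition 4.1 (Improvement at a smaller scale).** *Let $\theta,\varrho_0\in(0,\frac12)$. There are $\vartheta=\theta^{n_0}$, $C$ and $\eta>0$ with the following property. Suppose that*
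$$|m-m_0|+\sqrt\varepsilon+\delta\le\eta,\qquad\alpha^2+\ell^2\le\eta\delta,$$
*and that Cauchy data for (2.2) satisfy $\|u-V_{m,\alpha}\|_{k,2R}\le\delta$.*

*(i) The solution exists on the lens $\{\vartheta\varrho_0\le\varrho\le1,\ |x'|\le R+R\varrho^2\}$, where $\|u-V_{m,\alpha}\|_{C^5}\le C\delta$.*

*(ii) Let $|x_0'|\le4$. Translate the frame by $x_0'$ and multiply its scale by $\vartheta$. After a further change of frame of size $C\delta$, which preserves the scale, the new unknown satisfies*
$$\|u'-V_{m',\alpha'}\|_{k,2R}\le\tfrac12\vartheta^\gamma\delta,\qquad|m'-m|+|\alpha'-\vartheta^{r(m)-2}\alpha|\le C\delta.$$

Changes of frame are measured in the coordinates $(t,x,x')$ and the unknown $u$. A transverse translation adds a constant to $V_{m,\alpha}$, which we absorb in $y_*$.

*Proof.* We write $o(\delta)$ for $\delta$ times a factor which tends to zero with $\eta$ at fixed $\vartheta$. Constants $C'$ are independent of $\vartheta$.

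**1.** *Existence.* By (2.5) and Section 2.4, the solution exists on a slight enlargement of the lens. The difference $w=u-V_{m,\alpha}$ is $O(\delta)$ at order $k$ on each slice. This proves (i).

**2.** *Decay modulo $\mathcal E$.* We may assume that $x_0'=0$ and use only the data on $\Sigma_R$. Subtracting the equations gives $\mathcal Pw=o(\delta)$ at order $k-1$, for an operator $\mathcal P$ as in Lemma 3.1.

Let $w^0$ solve $\mathcal Lw^0=0$ with the Cauchy data of $w$, and let $w^1$ be its component in $\mathcal E$. The energy estimate gives $w-w^0=o(\delta)$ at order $k-1$. For a fixed $\gamma'\in(\gamma,1)$, Proposition 3.2 then yields
$$\|S_\varrho(w-w^1)\|_{k-1}\le C'\varrho^{\gamma'}\delta+o(\delta).$$
Since $w^1$ is smooth, $\mathcal P(w-w^1)=o(\delta)$ at order $k-1$. Lemma 3.1 recovers the last derivative:
$$\|S_{4\vartheta}(w-w^1)\|_k\le C'\vartheta^{\gamma'}\delta+o(\delta).$$
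A slight enlargement of the lens (3.2) with $R_0=R_1=R/2$ and $\varrho_1=\frac18$ contains a neighborhood of $D_{1/4}\Sigma_{2R}$. One more energy estimate gives the same bound for $S_\vartheta(w-w^1)$ on $\Sigma_{2R}$ and on its nearby affine images.

**3.** *Removal of $w^1$.* Rotating a frame through the angle $\lambda\phi$ in the $(X_1,X_j)$-plane gives the coordinates
$$\bar x=x+\phi x_j-\tfrac12\phi^2t+O(\lambda^2),\qquad\bar x_j=x_j-\phi t+O(\lambda^2).$$
After adjusting $v_*$, this adds $O(\lambda^2/\sqrt\varepsilon)=O(\ell^2)$ to $u$. The transformation is smooth up to $\ell=\varepsilon=0$.

Consider these two rotations, the translations of $t$ and $x$, the six changes $u\mapsto u+v_0+tv_1$, and the twelve parameters $(m,\alpha)$. They give a smooth $22$-parameter family of references. At $(m,\alpha,\ell,\varepsilon)=(m_0,0,0,0)$, its tangent vectors are the basis of $\mathcal E$. Some increments of size $O(\delta)$ therefore change the reference by $w^1+o(\delta)$, with all derivatives on compact sets.

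We choose $n_0$ so that $C'\vartheta^{\gamma'}\le\frac14\vartheta^\gamma$, and then choose $\eta$. ∎

### 4.2 A tree of frames

Fix $\varepsilon$ small. For $\ell_0$ small, put
$$\ell_n=\theta^n\ell_0,\qquad\lambda_n=\sqrt\varepsilon\,\ell_n,\qquad\delta_n=\theta^{\gamma n}\ell_0,\qquad\alpha_0=\ell_0^{3/4}.$$
Let $y$ be a classical solution for $\tau<T$. A *root* is a frame of scale $\lambda_0$, with Cauchy data on $\Sigma_{2R}$ which agree with $y$ where $\tau<T$ and satisfy

$$\|u-V_{m_0,\alpha_0}\|_{k,2R}\le\delta_0.\tag{4.1}$$

Each frame of level $n$ has one *child* for each $|x_0'|\le3$, obtained by translating by $x_0'$ and multiplying the scale by $\theta$. When $n+1$ is a multiple of $n_0$, we also make the correction of Proposition 4.1(ii), starting from the ancestor of level $n+1-n_0$. The accumulated translation is at most four. Along a branch,

$$m_{n+1}=m_n+O(\delta_n),\qquad\alpha_{n+1}=\theta^{r(m_n)-2}\alpha_n+O(\delta_n).\tag{4.2}$$

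Since $\frac12<r-2<\gamma<1$, induction shows that the ratios $\ell_n/\alpha_n\le\delta_n/\alpha_n$ and $\alpha_n^2/\delta_n$ are $O(\ell_0^{1/4})$ and decay geometrically. The construction therefore continues indefinitely. In each frame of level $n$, with its reference $V$,

$$\|u-V\|_{C^5(\mathcal D)}\le C\delta_n,\qquad\mathcal D=\{(t,x)\in\Omega,\ \varrho_0\le\varrho\le1,\ |x'|\le4\}.\tag{4.3}$$

On any fixed compact set where $V$ is smooth and $\nabla(u-V)=O(\delta_n)$, formulas (2.1) and (2.6) give

$$|\nabla y|\asymp\ell_n^{-1},\qquad\det\nabla y\asymp\alpha_n/\ell_n\gg J_0.\tag{4.4}$$

The solutions on the lenses thus solve (1.1). By uniqueness they agree with $y$ for $\tau<T$.

Along a branch the apexes converge. The limiting time is at least $T$, since (4.4) applies at the points $(t,x,x')=(-1,0,0)$. Successive apex times differ by $O(\delta_n\lambda_n)$. Hence, in every frame of level $n$, the time $T$ has a coordinate

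$$t_T\le C\delta_n.\tag{4.5}$$

## 5. The region behind the front

### 5.1 A weighted estimate on thin slabs

The domains $\mathcal D$ miss part of $\{\tau<T\}$ behind the front. This part receives waves emitted at all smaller scales, and we must show that they create no earlier singularity.

Take $\sigma\le\theta/5$ small, $K\ge2\sigma^{-3}$ and $\varrho_0=\theta K^{-1/3}/10$. In each frame consider
$$\mathcal B=\{-\sigma\le t<t_T,\quad-1+C_1t\le x\le-\theta^3/4,\quad|x'|\le2+x-C_1t\}.$$
Here $C_1$ is a constant, independent of $\theta$, for which the two moving faces have timelike outward conormals. We assume $C_1\sigma\le\frac1{10}$. The bottom of $\mathcal B$ lies in $\mathcal D$. For $w=u-V$, put
$$\mathcal A_i(t)=\sum_{|\beta|\le i}\|\nabla\partial^\beta w(t)\|_{L^2(\mathcal B_t)}.$$

**Proposition 5.1 (Regularity behind the front).** *If $\theta$, $\sigma$, $\varepsilon$ and $\ell_0$ are successively chosen small, then in every frame of level $n$,*
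$$(t_T-t)^{4/5}\mathcal A_3(t)+\mathcal A_2(t)+\|w_t(t)\|_{L^2(\mathcal B_t)}\le C\delta_n,\qquad-\sigma\le t<t_T.$$

*Proof.* Constants $C_0$ are independent of $\theta$, constants $C_\theta$ depend on $\theta$, and constants $C_K$ also depend on $\sigma$ and $K$. None depends on the number $M$ below.

Fix $T'<T$ and truncate all boxes at this time. In each frame, let $s\le2\sigma$ be the frame time remaining until $T'$. Split $\mathcal B$ into $\mathcal B^\circ=\mathcal B\cap\{x\le-\theta^3/2\}$ and the inflow zone $\mathcal I=\mathcal B\setminus\mathcal B^\circ$. Define
$$\mathcal X^2=\sup_ts^{8/5}\sum_{|\beta|\le3}\int_{\mathcal B_t^\circ}|\nabla\partial^\beta w|^2+\int_{\mathcal B^\circ}s^{8/5}|\partial_t^4w|^2.$$
We prove $\mathcal X\le M\delta_n$ by downward induction on $n$. By (4.5), the truncated boxes are empty for large $n$.

**1.** *The inflow.* We cover $\mathcal I$ using at most $C_0\theta^{-4}$ children. In their coordinates the pieces satisfy $-\frac35\le x\le-\frac15$, $|x'|\le1$ and $t\ge-\frac12$. Each piece therefore lies in the union of the child's $\mathcal B^\circ$ and $\mathcal D$.

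Changes of frame preserve time slices and spatial gradients. Up to $O(\delta_n)$, they and the changes of reference are translations followed by $S_\theta$. The induction hypothesis and (4.3) give

$$\bar{\mathcal X}:=\delta_n+\sup_ts^{4/5}\mathcal A_3\le C_0\mathcal X+C_\theta M\delta_n+C_K\delta_n.\tag{5.1}$$

For the pure time derivative we keep track of the powers of $\theta$. The volume element contributes $\theta^8$, the weight $\theta^{8/5}$, and $|\partial_t^4w|^2$ contributes $\theta^{-4}$. Thus

$$\theta^{-3}\int_{\mathcal I}s^{8/5}|\partial_t^4w|^2\le C_0\theta^{-3-4+8+\frac85-4}M^2\delta_{n+1}^2+C_K\delta_n^2\le C_0\theta^{1/5}M^2\delta_n^2+C_K\delta_n^2.\tag{5.2}$$

We used $\gamma>\frac45$ and $M\delta_n\le1$.

**2.** *The nonlinear terms.* We argue by continuity in time, assuming $\mathcal X\le2M\delta_n$. The slices $\mathcal B_t$ shrink, so integration in time gives
$$\mathcal A_2\le C_K\delta_n+C_0\sigma^{1/5}\bar{\mathcal X}.$$
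Hence $\nabla w=O(M\delta_n)$ uniformly. For $\ell_0$ small, (4.4) and (2.2) hold, and $\mathcal A_2,\bar{\mathcal X}\le1$.

Let $\mathcal P$ be the operator of Section 2.4 with coefficients $A(\nabla u)$. Then
$$\mathcal Pw=-\big(A^{ij}(\nabla u)-A^{ij}(\nabla V)\big)\partial_i\partial_jV-\mathcal N(V).$$
Take $\psi=\partial^\beta w$ with $|\beta|=3$. In three dimensions,
$$\|\partial\nabla w\|_{L^6}\le C_\theta\mathcal A_2,\qquad\|\partial\nabla w\|_{L^\infty}^2\le C_\theta\mathcal A_2\mathcal A_3,\qquad\|\partial^2\nabla w\|_{L^4}^4\le C_\theta\mathcal A_2\mathcal A_3^3.$$
With (2.5) and (2.8), these give
$$|\operatorname{div}J[\psi]|\le\mathcal F\,|\partial\psi|,\qquad\|\mathcal F(t)\|_{L^2}\le C_\theta(\delta_n+\mathcal A_3+\mathcal A_3^{3/2}).$$
Since $s^{8/5}\mathcal A_3^3\le s^{-4/5}\bar{\mathcal X}^3$, we obtain

$$\int_{\mathcal B}s^{8/5}\big(\mathcal F^2+|\nabla\psi|^2\big)\le C_\theta\sigma^{1/5}\bar{\mathcal X}^2.\tag{5.3}$$

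**3.** *The energy identity.* We may choose $\Gamma$ independently of $\theta$. Formula (2.7) then gives
$$J^t\ge C_0^{-1}|\nabla\psi|^2,\qquad-2|\psi_t|^2-C_0|\nabla\psi|^2\le J^x\le-\tfrac12|\psi_t|^2+C_0|\nabla\psi|^2.$$
Let $\chi(x)\in[0,1]$ equal $e^x$ on $\mathcal B^\circ$, vanish at $x=-\theta^3/4$, and satisfy $|\chi'|\le C_0\theta^{-3}$. We integrate the divergence of $s^{8/5}\chi J$.

The moving faces and the derivative of $s^{8/5}$ have the favorable sign. On $\mathcal B^\circ$, the term $\chi'J^x$ controls $|\psi_t|^2$ and absorbs the corresponding factor in $\mathcal F|\partial\psi|$. On $\mathcal I$, we use (5.2) if $\psi=\partial_t^3w$. For every other $\psi$, the derivative $\psi_t$ contains a spatial derivative and is covered by (5.3). Adding the bound for $\mathcal A_2$ and using (5.1), we find
$$\mathcal X^2\le C_0\theta^{1/5}M^2\delta_n^2+C_\theta\sigma^{1/5}(\mathcal X^2+M^2\delta_n^2)+C_K\delta_n^2.$$

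Choose $\theta$ with $C_0\theta^{1/5}\le\frac18$, then $\sigma$ with $C_\theta\sigma^{1/5}\le\frac18$, and finally $M^2\ge8C_K$. This gives $\mathcal X\le M\delta_n$, and closes both the continuity argument and the induction. Taylor's formula in $t$ bounds $w_t$ by the data at $t=-\sigma$ and the weighted norm of $\partial_t^4w$. We conclude by letting $T'\uparrow T$. ∎

### 5.2 Classification of the points at the final time

The *core* of a frame is $\{-\frac14<t\le t_T,\ |x|<\frac12,\ |x'|<1\}$. A point at time $T$ is *regular* if $y$ extends smoothly to it.

**Proposition 5.2 (Regular points and cusp points).** *A point $(T,X_*)$ in the core of a root is either regular or the limit of the apexes of a branch. In the second case we call it a cusp point. Near a cusp point one has $|\nabla y|\le C(T-\tau)^{-1}$ and $\det\nabla y\to\infty$, and the limits in Theorem 1.1(iii) hold.*

*Proof.* Consider a point in the core of a frame of level $n$. If $|x|>\theta^3/3$ or $t<-\sigma$, then all nearby points with $\tau<T$ lie in $\mathcal D\cup\mathcal B$. There, (4.3) and Proposition 5.1 give (4.4) and $\partial\nabla y\in L^1_\tau L^\infty_X$. If the point has time $T$, it is regular by the continuation criterion.

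Otherwise the point lies in the core of the child with $x_0'=x'$, and we repeat the argument. If this descent never stops, the point is the limit of the apexes.

For a point with $\tau<T$ the descent stops at some level $n$. Then (4.4) holds and $T-\tau\le\lambda_n$, which gives the bound on $\nabla y$. Points approaching a cusp point lie in the cores of its branch up to arbitrarily high levels. Starting their descent there proves $\det\nabla y\to\infty$.

The cusp point has coordinates $O(\delta_n)$ in the frame of level $n\ge1$. The rotations converge at the rate $O(\delta_n\lambda_n)$ to some $Q_\infty$, and we put $\mathbf n=Q_\infty e_1$. By (4.2), $m_n\to m$ geometrically, and $\alpha_n\theta^{-n(r(m)-2)}$ has a positive limit.

Given $\lambda$, choose $n$ with $\theta/2\le\lambda/\lambda_n\le1/2$. The points in Theorem 1.1(iii) then lie in $\mathcal D$. Formulas (2.1), (2.6) and (4.3), together with homogeneity, give both limits with $\kappa=3-r(m)$. ∎

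## 6. Construction of the initial data

### 6.1 A plane wave

**An approximate solution.** We work in a frame of scale $\lambda_0$ with $Q=I$, $X_0=0$, and $\tau=0$ at $t=-2$. In Lemma 2.2, take $\phi_1=\phi_2$ nondecreasing, equal to the identity on a large interval, and constant near $\pm\infty$. This gives a wave $\tilde U$.

Let $\tilde Z$ solve the corresponding longitudinal transport equation. We choose its data at $t=-2$ to equal $Z$ on a large interval, with positive derivative, constant near $\pm\infty$. Put $\tilde V=\tilde U+\alpha_0\tilde Ze_1$, and consider the two regions
$$\{-2\le t\le-\sigma\},\qquad\{(t,x)\in\Omega:\ -2\le t\le4,\ \varrho\ge\varrho_0\}.$$
On both, $\tilde V$ is smooth, and $\mathcal N(\tilde V)=O(\ell_0^{3/2})$ has compact support in $x$. Moreover $\tilde V=V_{m_0,\alpha_0}$ near $\mathcal D$.

**The exact solution.** We solve (2.2) with the Cauchy data of $\tilde V$ at $t=-2$. For $f=u_x$ and $\pi=\lambda_0^2u_t-u_x$, the equations are

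$$f_t=\lambda_0^{-2}(f+\pi)_x,\qquad\pi_t=\lambda_0^{-2}(f+\pi)_x+A^{11}(f)f_x.\tag{6.1}$$

The symmetrizer is $\operatorname{diag}(I+\lambda_0^2A^{11},I)$, and the singular part has constant coefficients. Energy estimates are therefore uniform in $\lambda_0$. The left boundary of the second region is an outflow boundary, by Section 3.1. Thus the solution exists on both regions, and all $x$-derivatives of positive order of $w=u-\tilde V$ are $O(\ell_0^{3/2})$. In particular $\det\nabla y\gg J_0$ there.

The function $w$ vanishes for large positive $x$. The equation expresses $(2\partial_x-\lambda_0^2\partial_t)w_t$ in terms of $w_x$, $w_{xx}$ and $\mathcal N(\tilde V)$. We integrate along this vector field from large $x$, and repeat after differentiating. For $t\ge-\frac32$ and bounded $x$, all derivatives of $w$ are then $O(\ell_0^{3/2})$. Hence (4.1) holds with $\delta_0/2$.

Let $\bar y$ be this plane wave and $\bar T$ its maximal time. By (4.5), $\bar T$ is finite.

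**Regularity away from the front.** We claim that, up to $\bar T$,

$$\nabla\bar y\text{ and }\partial\nabla\bar y\text{ are bounded on }\{|x|\ge\tfrac14\},\text{ with }\det\nabla\bar y\gg J_0.\tag{6.2}$$

For $x\ge\frac14$ or $t\le-\sigma$, this was just proved. For the remaining part, we apply the $H^2$ estimate for (6.1) to the difference from $\tilde V$. We use a cutoff equal to one for $x\le-\frac12$ and to zero for $x\ge-\frac14$.

In the transition zone, the fluxes are bounded by a constant times $\sum_{i\le2}(|\partial_x^iw_t|^2+|\partial_x^iw_x|^2)$, since the difference of $f+\pi$ is $\lambda_0^2w_t$. Their integral is $O(\delta_0^2)$ by Proposition 5.1. The difference is therefore $O(\delta_0)$ in $H^2$. As $\delta_0\ll\alpha_0$, this proves (6.2).

By the continuation criterion and Proposition 5.2, $\bar y$ has a cusp point at time $\bar T$. From now on $\ell_0$ is fixed, and constants may depend on it.

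### 6.2 Local stability of the plane wave

**Proposition 6.1.** *There are $\eta_1\in(0,\bar T)$ and $\eta_2>0$ with the following property. Let $y$ be a classical solution on $[0,T)\times\mathbb R^3$. Suppose that its initial values $(y_\tau,\nabla y)$ are $\eta_2$-close to those of $\bar y$ in $H^{k+1}$ of the unit ball about a point $X_*$.*

*(i) If $T\le\bar T+\eta_1$, then $(T,X_*)$ is a regular point or a cusp point.*

*(ii) If $X_*=0$, then $T\le\bar T+\eta_1$.*

*Proof.* If $|X_{*1}|>\frac18$, the data are close to a constant state near $X_*$, and (i) follows from continuous dependence. Otherwise we work in the shrinking cubes of half-side $\frac14-3\tau$ about $X_*$. The wave speeds are less than two wherever $\det\nabla y\ge J_0$.

By continuous dependence, the transverse translates of our frame with apexes in the initial cube are roots for $y$, after adjusting $y_*$. Proposition 5.2 covers the points with $|x|<\frac12$. It remains to treat $|x|\ge\frac12$. We may assume that $T>\bar T-\eta_1$, since continuous dependence suffices for earlier times.

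Put $\mathsf U=(y_\tau,\nabla y)$ and $s=T-\tau$. Let $\mathsf E$ be the standard energy of $\nabla\mathsf U$ in $H^2$ on the cubes, with a cutoff vanishing for $|x|\le\frac14$ and equal to one for $|x|\ge\frac13$. Let $\mathsf M(\tau)$ be the supremum of $|\nabla\mathsf U|$ over the part of the cube where $|x|\ge\frac14$.

For $t\ge-\sigma$, (4.3) and Proposition 5.1 bound $\|\nabla\mathsf U\|_{H^2}$ by $Cs^{-4/5}$ in the transition zones. As long as $\nabla y$ stays near the range in (6.2), the usual energy and Sobolev inequalities give
$$\mathsf E'\le C(1+\mathsf M)(\mathsf E+s^{-8/5}),\qquad\mathsf M\le C(\mathsf E^{1/2}+s^{-4/5}).$$
Hence $\mathsf M\le Cs^{-4/5}\exp\big(C\int\mathsf M\big)$.

Up to time $\bar T-\eta_1$, (6.2) bounds $\mathsf M$ independently of $\eta_1$, provided $\eta_2$ is small depending on $\eta_1$. On the remaining interval, a continuity argument gives $\int\mathsf M\le C\eta_1^{1/5}$ for $\eta_1$ small. This also keeps $\nabla y$ in the required range. The continuation criterion proves (i).

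For (ii), follow the branch of a cusp point of $\bar y$ to a large level $n$ divisible by $n_0$. Proposition 4.1 gives the error $\delta_n/2$ there. By continuous dependence on finitely many lenses, the perturbed solution has error at most $\delta_n$ in the same frame. Continuing the tree from that frame gives $T\le\bar T+C\lambda_n$, by (4.5). ∎

### 6.3 Localization and proof of the main results

*Proof of Theorem 1.1.* Write the planar data as $B_0X'+\Upsilon(X_1)$ and $\Upsilon_1(X_1)$. The functions $\Upsilon'$ and $\Upsilon_1$ are constant on each component of $\{|X_1|\ge1\}$. The first component of $\Upsilon'$ has a positive lower bound, so the initial deformation is a diffeomorphism.

Fix a small $\eta_3$. By isotopy extension, there are regular data $(\hat y_0,\hat y_1)$ which equal the planar data on $|X|\le3/\eta_3$. Their solution $\hat y$ exists for some positive time.

For $\Lambda$ large, choose a smooth function $\bar\mu:\mathbb R^3\to[1,\Lambda]$ such that
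$$\bar\mu(0)=1,\qquad\bar\mu(\xi)=\Lambda\ \text{ for }|\xi|\ge\Lambda,\qquad|\nabla^i\bar\mu|\le C_i\bar\mu^{1-i},$$
with $C_i$ independent of $\Lambda$. Put $\mu(X)=\bar\mu(\eta_3X)$, and define
$$(y_0,y_1)=\begin{cases}\big(B_0X'+\mu\Upsilon(X_1/\mu),\ \Upsilon_1(X_1/\mu)\big),&|X|\le3\Lambda/\eta_3,\\[2pt]\big(\Lambda\hat y_0(X/\Lambda),\ \hat y_1(X/\Lambda)\big),&|X|\ge\Lambda/\eta_3.\end{cases}$$
The two formulas agree on the overlap.

Equation (1.1) is invariant under the simultaneous dilation of $\tau$, $X$ and $y$. For $|X_*|\le2\Lambda/\eta_3$, we divide these variables by $\mu(X_*)$. On the resulting unit ball, $(y_1,\nabla y_0)$ is $C\eta_3$-close to the planar data in $H^{k+1}$. Here $C$ is independent of $\Lambda$ and $X_*$, because $\Upsilon'$, $\Upsilon_1$ and $\Upsilon-X_1\Upsilon'$ are constant near $\pm\infty$.

Take $C\eta_3<\eta_2/2$. Then $\det\nabla y_0>0$, and $y_0$ is the identity outside a compact set. Hence $y_0$ is a diffeomorphism and the data are regular.

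Now consider any regular data sufficiently close to these in $H^{k+2}\times H^{k+1}$, and let $T$ be the maximal time. Proposition 6.1(ii), applied at the origin, gives $T\le\bar T+\eta_1$. Since $\mu\ge1$, Proposition 6.1(i) applies after dilation at every $|X_*|\le2\Lambda/\eta_3$. For $|X_*|\ge2\Lambda/\eta_3$ and $\Lambda$ large, finite propagation speed shows that the solution stays close to $\Lambda\hat y(\tau/\Lambda,X/\Lambda)$, and is regular.

Thus every point at time $T$ is a regular point or a cusp point. The set $\mathcal C$ of cusp points is closed and bounded, and it is nonempty because $T$ is maximal. Proposition 5.2 gives (ii) and (iii). By compactness it also gives the lower bound on $\det\nabla y$ and the upper bound on $\nabla y$ in (i). The lower bound on $\|\nabla y\|_{L^\infty}$ follows from (iii). ∎

*Proof of Corollary 1.2.* On any compact subset of $\{\det F>0\}$, the energy $W$ agrees with a uniformly convex function of $(F,\operatorname{cof}F,\det F)$. Indeed, add a small multiple of $|\operatorname{cof}F|^2+(\det F)^2$, viewed as a function of the minors. Subtract the same expression, cut off and viewed as a function of $F$, and use Lemma 2.1.

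A Lipschitz entropy solution therefore solves Qin's augmented system [24], which has a uniformly convex entropy. For such a system, a bounded entropy solution coincides with a Lipschitz solution having the same data [8, Chapter V]. The entropy solution would equal $y$ on $[0,T)$, which contradicts Theorem 1.1(i). ∎

## References

1. X. An, H. Chen, and S. Yin, Low regularity ill-posedness for elastic waves driven by shock formation, arXiv:2003.03195.
2. J. M. Ball, Convexity conditions and existence theorems in nonlinear elasticity, *Arch. Rational Mech. Anal.* 63 (1977).
3. J. M. Ball, Discontinuous equilibrium solutions and cavitation in nonlinear elasticity, *Philos. Trans. Roy. Soc. London A* 306 (1982).
4. J. M. Ball, Some open problems in elasticity, in *Geometry, Mechanics, and Dynamics*, Springer, 2002.
5. A. Bressan and Y. Zheng, Conservative solutions to a nonlinear variational wave equation, *Comm. Math. Phys.* 266 (2006).
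6. J. Chen, S. Shkoller, and V. Vicol, Smooth and stable Euler implosions, arXiv:2605.00808.
7. S. Cicortas, I. Rodnianski, and E. Sandine, Instability of self-similar implosions for the compressible Euler equations, arXiv:2611.07762.
8. C. M. Dafermos, *Hyperbolic Conservation Laws in Continuum Physics*, 4th ed., Springer, 2016.
9. M. Dafermos and I. Rodnianski, Lectures on black holes and linear waves, *Clay Math. Proc.* 17 (2013).
10. R. Donninger and F. Moscatelli, Blowup stability of wave maps without symmetry, arXiv:2601.19516.
11. E. V. Ferapontov, Nonlocal Hamiltonian operators of hydrodynamic type: differential geometry and applications, *Amer. Math. Soc. Transl.* 170 (1995).
12. J. Giesselmann and A. E. Tzavaras, Singular limiting induced from continuum solutions and the problem of dynamic cavitation, arXiv:1306.6084.
13. H. Hennion, Sur un théorème spectral et son application aux noyaux lipchitziens, *Proc. Amer. Math. Soc.* 118 (1993).
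14. H. K. Jenssen, Blowup for systems of conservation laws, *SIAM J. Math. Anal.* 31 (2000).
15. H. K. Jenssen and A. A. Johnson, New self-similar Euler flows: gradient catastrophe without shock formation, arXiv:2205.15876.
16. F. John, Formation of singularities in one-dimensional nonlinear wave propagation, *Comm. Pure Appl. Math.* 27 (1974).
17. S. Klainerman and A. Majda, Singular limits of quasilinear hyperbolic systems with large parameters and the incompressible limit of compressible fluids, *Comm. Pure Appl. Math.* 34 (1981).
18. D.-X. Kong and C. Wei, Formation and propagation of singularities in one-dimensional Chaplygin gas, arXiv:1311.3737.
19. P. G. LeFloch, A theory of nonlinear relativistic elastodynamics with shocks, cavitation, and rank loss, arXiv:2611.40066.
20. J. Luk, On the local existence for the characteristic initial value problem in general relativity, *Int. Math. Res. Not.* (2012).
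21. A. Majda, *Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables*, Springer, 1984.
22. F. Merle, P. Raphaël, I. Rodnianski, and J. Szeftel, On the implosion of a compressible fluid I, II, *Ann. of Math.* 196 (2022).
23. K. A. Pericak-Spector and S. J. Spector, Nonuniqueness for a hyperbolic system: cavitation in nonlinear elastodynamics, *Arch. Rational Mech. Anal.* 101 (1988).
24. T. Qin, Symmetrizing nonlinear elastodynamic system, *J. Elasticity* 50 (1998).
25. J. Speck, Stable ODE-type blowup for some quasilinear wave equations with derivative-quadratic nonlinearities, arXiv:1709.04778.
26. N. Turok, Grand unified strings and galaxy formation, *Nuclear Phys. B* 242 (1984).
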